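\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tZ}{\widetilde{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\grad}{grad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
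\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Open Saito theory and Kontsevich matrix models]{Open Saito theory and Kontsevich matrix models for all simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The total descendant potential of the singularity $A_N$ is computed by the generalized Kontsevich integral, whose action is a solution of the open WDVV equations. A.~Alexandrov and T.~Milanov found a matrix model in type $D$ and posed the problem of finding one for $E_6$, $E_7$ and $E_8$. We solve this problem by a construction that is uniform in the types $A$, $D$ and $E$. To a simple singularity we associate a polynomial in four noncommuting variables. On $1\times1$ matrices its critical values solve the open WDVV equations. On matrices of arbitrary size its formal integral with an external field equals, in all genera, the total ancestor potential in Miwa variables. This gives a ribbon graph formula for the FJRW intersection numbers of all simple singularities.
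\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In his proof of Witten's conjecture M.~Kontsevich~\cite{Kon92} expressed the intersection numbers on the moduli spaces of stable curves through the asymptotic expansion of the matrix integral
\begin{gather}\label{eq:GKM}
\int\exp\left(\frac{1}{\eps}\Tr\big(Q(S)-\Lambda S\big)\right)dS
\end{gather}
with a cubic polynomial $Q$. For $Q(s)=s^{N+2}$ the same integral gives the total descendant potential of the singularity $A_N$~\cite{AvM92,KMMMZ92,Giv03}. Such a potential is defined for every simple singularity. It is the generating series of the Fan--Jarvis--Ruan--Witten (FJRW) intersection numbers of the mirror singularity~\cite{FJR13,FFJMR10} and a tau-function of the Kac--Wakimoto hierarchy of the same type~\cite{GM05,FGM10}.

\bigskip

A matrix model for the singularities $D_N$ was found almost thirty years later by A.~Alexandrov and T.~Milanov~\cite{AM20}. In the introduction to their paper they predicted that a model also exists for $E_6$, $E_7$ and $E_8$, and left its construction as an open problem. To our knowledge, no model of Kontsevich type has been found for these singularities.

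\bigskip

The action of the model~\eqref{eq:GKM} has a meaning in the theory of Frobenius manifolds. Consider a Frobenius manifold with flat coordinates $t^1,\ldots,t^N$, unit $\frac{\p}{\p t^1}$ and structure constants $c_{ij}^k$. The {\it open WDVV equations} for a function $F^o(t^1,\ldots,t^N,s)$ are
\begin{align}
c_{ij}^lF^o_{lk}+F^o_{ij}F^o_{sk}&=c_{kj}^lF^o_{li}+F^o_{kj}F^o_{si},\label{eq:oWDVV1}\\
c_{ij}^lF^o_{ls}+F^o_{ij}F^o_{ss}&=F^o_{si}F^o_{sj},\label{eq:oWDVV2}
\end{align}
where the subscripts of $F^o$ denote derivatives and we sum over $l$. A.~Basalaev and A.~Buryak~\cite{BB21} obtained solutions in types $A$ and $D$ from an extension of Saito theory. In type~$A$ the solution is a primitive of the universal unfolding~\cite{Bur18}, so that at the origin it is a multiple of $s^{N+2}$. In type $D$ it has a pole. They also proved that in types $D$ and $E$ there is no homogeneous polynomial solution.

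\bigskip

We show that polynomiality is restored for all simple singularities if $s$ is accompanied by three more variables. Let $f_v(x_1,x_2,x_3)$ be a universal unfolding of a simple surface singularity. We construct a quasi-homogeneous polynomial function of four matrices,
\begin{gather}\label{eq:W intro}
\cW=\Tr\big(X_1[X_2,X_3]+Sf_v(X_1,X_2,X_3)+\text{terms with at least two letters $S$}\big).
\end{gather}
Its coefficients belong to $\QQ[v]$ and are found from finitely many systems of linear equations (Theorem~\ref{thm:existence}). For $1\times1$ matrices the critical values of $\cW$ with respect to $x_1,x_2,x_3$ solve the open WDVV equations (Theorem~\ref{thm:critical}).

\bigskip

Our main result is Theorem~\ref{thm:main}. It says that the normalized formal Gaussian expansion of
$$
\int\exp\left(\frac1\eps\big(\cW-\Tr\Lambda S\big)\right)dS\,dX_1\,dX_2\,dX_3
$$
is the total ancestor potential at the point $v$, evaluated at Miwa variables that are given by periods of vanishing cycles. For $v=0$ this is a Kontsevich model for the total descendant potential, and it determines all the correlators. We thus obtain an analogue of Kontsevich's ribbon graph formula for every simple singularity (Corollary~\ref{cor:ribbon}). The actions for $D_4$ and $E_6$ are written out in Example~\ref{ex:explicit}. All matrix integrals in the paper are formal, and we do not discuss cycles of integration.

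\bigskip

Several earlier ideas enter the construction. The interpretation of the Kontsevich action as an action for open strings is due to D.~Gaiotto and L.~Rastelli~\cite{GR05}. Superpotentials with several boundary variables were derived from $A_\infty$-relations in~\cite{HLL05} and computed for matrix factorizations of $E_6$ in~\cite{KO06}. Our potential is modelled on the Koszul matrix factorization, whose endomorphisms deform an exterior algebra~\cite{Dyc11}. For scalar $S$ it is a Calabi--Yau potential of the kind studied in~\cite{Gin06,EG10}. S.~Barannikov discovered that solutions of a noncommutative master equation give equivariantly closed matrix integrals~\cite{Bar10} and applied localization to them~\cite{Bar17}. Finally, the inversion of a period is B.~Dubrovin's construction of a superpotential~\cite{Dub99}, and its relation to the open WDVV equations is known (see~\cite{Alc17,AL26}). What is new in Theorem~\ref{thm:critical} is that these algebraic solutions are critical values of the polynomial~\eqref{eq:W intro}.

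\bigskip

The proof of the main theorem uses neither free fermions nor a reduction to an eigenvalue integral. The coefficients on both sides are rational functions on a power of a curve whose sheets are labelled by the roots. The master equation removes the poles at coinciding eigenvalues of~$\Lambda$. At all but $N$ of the ramification points both sides satisfy differential equations of Airy type, which determine their polar parts. The remaining poles are too mild to be compatible with quasi-homogeneity, unless the two sides agree.

\section{Saito Frobenius manifolds and ancestor potentials}\label{sec:Saito}

In this section we fix our normalizations and state the known results on which we rely.

\subsection{Simple singularities}

Let $W$ be a Weyl group of type $A_N$, $D_N$ or $E_N$, with Coxeter number $h$. We assume that $N\ge2$, since the case $A_1$ is Kontsevich's theorem. We use the following polynomials $f$ and weights $d_i=\wt x_i$:
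$$
\begin{array}{lllll}
A_N:&x_1^{N+1}+x_2x_3,&&(1,\frac h2,\frac h2),&h=N+1,\\[2pt]
D_N:&x_1^{N-1}+x_1x_2^2+x_3^2,&&(2,N-2,N-1),&h=2N-2,\\[2pt]
E_6:&x_1^4+x_2^3+x_3^2,&&(3,4,6),&h=12,\\[2pt]
E_7:&x_1^3x_2+x_2^3+x_3^2,&&(4,6,9),&h=18,\\[2pt]
E_8:&x_1^5+x_2^3+x_3^2,&&(6,10,15),&h=30.
\end{array}
$$
Any other equation of the singularity with rational coefficients and the same weights would serve equally well. We have $\wt f=h$ and $d_1+d_2+d_3=h+1$.

Choose a monomial basis $\phi_1=1,\phi_2,\ldots,\phi_N$ of the local algebra and put $f_v:=f+\sum v_i\phi_i$. Then $\wt v_i=m_i+1$, where $0<m_i<h$ are the exponents of $W$. The Saito Frobenius manifold~\cite{Sai83} is $\CC^N$ with the product $\circ$ of the Jacobian algebra of $f_v$, the unit $e=\frac{\p}{\p v_1}$ and the metric
$$
\eta\left(\frac{\p}{\p v_i},\frac{\p}{\p v_j}\right):=-\Res\frac{\phi_i\phi_j\,dx_1dx_2dx_3}{\p_1f_v\,\p_2f_v\,\p_3f_v}.
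$$
Its conformal dimension is $\delta=1-\frac2h$. We call $v$ {\it generic} if $f_v$ has $N$ distinct critical values $u_1,\ldots,u_N$. If $-\kappa_i$ is the Hessian determinant at the $i$-th critical point, then the vectors $e_i:=\sqrt{\kappa_i}\frac{\p}{\p u_i}$ are orthonormal.

\subsection{Periods}

We call a pair $(v,\lambda)$ {\it regular} if $\lambda$ is not a critical value of $f_v$. The vanishing cycles of the surface $\{f_v=\lambda\}$ then form the root system of $W$. It has $Nh$ roots, and we normalize the scalar product by $(\alpha,\alpha)=2$. For a homology class $\alpha$ put
$$
s_\alpha(v,\lambda):=\frac{1}{2\pi\sqrt{-1}}\int_\alpha\frac{dx_1dx_2dx_3}{df_v},\qquad I^{(k)}_\alpha:=-\p_\lambda^k\grad_\eta s_\alpha,\qquad\bff_\alpha:=\sum_{k\ge0}I_\alpha^{(k)}(-z)^k.
$$
The function $s_\alpha$ has weight $1$, where $\wt\lambda=h$. The period map identifies $\CC^N$ with the quotient $\fh/W$ of the reflection representation, and the discriminant with the image of the mirrors~\cite{Loo75}. Under this identification $s_\alpha(v,\lambda)$ is the value of the linear function $\alpha$ at a preimage of $(v_1-\lambda,v_2,\ldots,v_N)$.

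Let $v$ be generic and let $\beta$ be the cycle that vanishes at $\lambda=u_i$. The local monodromy is the reflection in $\beta$, and $s_\alpha$, $I_\alpha^{(k)}$ are holomorphic at $u_i$ if $(\alpha,\beta)=0$. Define $I_\beta^{(k)}$ for $k<0$ by repeated integration from $u_i$. In flat coordinates we have~\cite{Giv03,GM05}
\begin{gather}\label{eq:GM}
\frac{\p I^{(k)}_\beta}{\p t^j}=-\frac{\p}{\p t^j}\circ I_\beta^{(k+1)},\qquad s_\beta=\eta(I_\beta^{(-1)},e).
\end{gather}
Let $R(z)=1+R_1z+\ldots$ be Givental's $R$-matrix at $v$, which satisfies $R^{-1}(z)=R^T(-z)$. Put
$$
y:=\sqrt{2(\lambda-u_i)},\qquad\ba:=\sum_{k\ge0}\frac{(2k-1)!!}{y^{2k+1}}z^k,\qquad b_k:=\frac{y^{2k+1}}{(2k+1)!!},\qquad\bb:=\sum_{k\ge0}b_k(-z)^{-k-1}.
$$
By the same papers, for the appropriate sign of $y$ we have
\begin{gather}\label{eq:periods and R}
\sum_{k\in\mathbb Z}I^{(k)}_\beta(-z)^k=2R(z)(\ba+\bb)e_i.
\end{gather}
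The constant here is checked on the function $u_i+cx_1^2+x_2x_3$, for which $\kappa_i=2c$ and $s_\beta=2y/\sqrt{2c}$.

\subsection{The ancestor potential}

For $\xi(z)\in T_v\CC^N[[z]]$ we write the total ancestor potential as
$$
\cA_v(\xi):=\exp\sum_{\substack{g\ge0,\ m\ge1\\2g-2+m>0}}\frac{\eps^{2g-2+m}}{m!}\big\langle\xi(\psi_1),\ldots,\xi(\psi_m)\big\rangle^v_g.
$$
So the usual times are $\eps\xi$ and $\hbar=\eps^2$. For generic $v$ the correlators are defined by Givental's formula~\cite{Giv01}
\begin{gather}\label{eq:Givental}
\cA_v(\xi)=c(\eps)\Big(e^{\frac12V(\p,\p)}\prod_{i=1}^N\tau_i\Big)(R^{-1}\xi),\qquad c(\eps)\in1+\eps\CC[[\eps]].
\end{gather}
Here $\xi=\sum\xi^i_kz^ke_i$ and
$$
V(\p,\p)=\sum\eta(e_i,V_{kl}e_j)\frac{\p^2}{\p\xi^i_k\p\xi^j_l},\qquad\sum V_{kl}z_1^kz_2^l=\frac{1-R^{-1}(z_1)R(-z_2)}{z_1+z_2}.
$$
The function $\tau_i$ is the Witten--Kontsevich tau-function with genus parameter $\kappa_i\eps^2$, evaluated at the times $\sqrt{\kappa_i}\,\eta(e_i,\eps\xi+ze-zR^{-1}e)$. Since $ze-zR^{-1}e=O(z^2)$, a dimension count gives $\log\tau_i\in\eps\,\CC[\xi^i_0,\xi^i_1,\ldots][[\eps]]$.

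The correlators extend holomorphically to all $v\in\CC^N$~\cite{Mil14}, and $\cA_0$ is the total descendant potential. A correlator vanishes if its total degree in the $\psi$-classes exceeds $3g-3+m$. By the homogeneity of the correlators,
\begin{gather}\label{eq:weight of correlators}
\wt\big\langle\bff_{\alpha_1}(v,\lambda_1),\ldots,\bff_{\alpha_m}(v,\lambda_m)\big\rangle_g^v=-(h+1)(2g-2+m).
\end{gather}

\section{Noncommutative open potentials}

In this section we construct the polynomial~\eqref{eq:W intro} and relate its critical values to periods.

\subsection{The master equation}

Let $X_0=S,X_1,X_2,X_3$ be $n\times n$ matrices with even entries, and let $\Theta_0=C,\Theta_1,\Theta_2,\Theta_3$ be $n\times n$ matrices with odd entries. Functions of these entries are polyvector fields on $\mathrm{Mat}_n^4$. We consider the divergence operator
$$
\Delta:=\sum_{i=0}^3\sum_{a,b=1}^n\frac{\p^2}{\p(X_i)_{ab}\,\p(\Theta_i)_{ba}}
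$$
and the Schouten bracket, which for even $F$ is $\{F,G\}=\Delta(FG)-\Delta(F)G-F\Delta(G)$. Put
$$
\mu:=\sum_{i=1}^3[X_i,\Theta_i],\qquad\Gamma:=\Tr(C\mu-SC^2),\qquad\cV_0:=\Tr X_1[X_2,X_3].
$$
The derivation $\{\Gamma,\cdot\}$ acts by
\begin{gather}\label{eq:Gamma}
S\mapsto\mu-[C,S],\qquad C\mapsto-C^2,\qquad X_i\mapsto-[C,X_i],\qquad\Theta_i\mapsto-[C,\Theta_i],\qquad1\le i\le3,
\end{gather}
where the brackets are supercommutators. It follows that $\{\Gamma,\Gamma\}=0$ and $\Delta\Gamma=0$.

Let $\cL$ be the span of the traces of non-empty words in $S$ and $X_i,\Theta_i$, $1\le i\le3$, considered for all $n$ at once. The letter $C$ is not allowed. By invariant theory, $\cL$ is the space of cyclic words with the Koszul sign rule, and the products of two traces, including $\Tr1=n$, form the supersymmetric square of $\CC n\oplus\cL$. The bracket of two traces is a sum of traces, and $\Delta$ of a trace is a sum of products of two traces.

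We grade $\cL=\bigoplus\cL_k$ by $\deg X_i=0$, $\deg\Theta_i=1$ for $1\le i\le3$, and $\deg S=2$. The bracket has degree $-1$. The differential $d:=\{\Gamma+\cV_0,\cdot\}$ on $\cL$ is induced by the derivation
\begin{gather}\label{eq:d}
dX_i=0,\qquad d\Theta_1=[X_2,X_3],\qquad d\Theta_2=[X_3,X_1],\qquad d\Theta_3=[X_1,X_2],\qquad dS=\mu.
\end{gather}
For $n=1$ we use the letters $s,x_i,\theta_i$. An element of $\cL_1$ then becomes $\sum a_i(x)\theta_i$, and we let $\rho_1$ send it to the vector field $\sum a_i\p_i$. We let $\rho_2\colon\cL_2\to\CC[x_1,x_2,x_3]$ be the coefficient of $s$.

\begin{definition}
A {\it noncommutative open potential} of a polynomial $\varphi(x_1,x_2,x_3)$ is a sum $\cV=\cV_0+\cV_1+\ldots$, with $\cV_k\in\cL_{2k}$ and $\rho_2(\cV_1)=\varphi$, that satisfies the {\it master equation} $\{\Gamma+\cV,\Gamma+\cV\}=0$. Equivalently,
\begin{gather}\label{eq:recursion}
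d\cV_1=0,\qquad d\cV_k=-\frac12\sum_{j=1}^{k-1}\{\cV_j,\cV_{k-j}\},\quad k\ge2.
\end{gather}
We put $\cW:=\cV|_{\Theta=0}$ and $w(s,x):=\cW|_{n=1}=s\varphi(x)+O(s^2)$.
\end{definition}

The same definition applies to a formal power series $\varphi$, if we complete $\cL$ by the length of words.

\begin{example}\label{ex:A}
Let $\varphi=Q'(x_1)+x_2x_3$. Consider the even and the odd supermatrix
$$
\mathbf M=\begin{pmatrix}X_1+\frac12S&\Theta_3\\-\Theta_2&X_1-\frac12S\end{pmatrix},\qquad\mathbf C=\begin{pmatrix}\frac12\Theta_1+C&X_2\\-X_3&\frac12\Theta_1-C\end{pmatrix}.
$$
They are canonically conjugate variables. The function $\str(\mathbf M\mathbf C^2)$ is the Lie--Poisson bivector of $\mathfrak{gl}(n|n)$, and $\str Q(\mathbf M)$ is a Casimir. Hence $\str(Q(\mathbf M)-\mathbf M\mathbf C^2)$ has zero bracket with itself. Expanding, we find that it equals $\Gamma+\cV$, where $\cV$ is a noncommutative open potential of $\varphi$ and
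$$
\cW=\Tr\left(X_1[X_2,X_3]+\tfrac12S(X_2X_3+X_3X_2)+Q\left(X_1+\tfrac12S\right)-Q\left(X_1-\tfrac12S\right)\right).
$$
For the singularity $A_N$ one can take for $Q$ the function $F^o_{A_N}$ of~\cite{BB21}.
\end{example}

\begin{lemma}\label{lem:homology}
We have $H_k(\cL,d)=0$ for $k\ge3$. The map $\rho_2$ identifies $H_2(\cL,d)$ with $\CC[x_1,x_2,x_3]$, and $\rho_1$ identifies $H_1(\cL,d)$ with the space of divergence-free polynomial vector fields.
\end{lemma}
\begin{proof}
The free algebra with the differential~\eqref{eq:d} is the cobar construction of the Koszul dual coalgebra of $\CC[x_1,x_2,x_3]$, so it is a free resolution of this algebra (see~\cite{Gin06}). By a theorem of B.~Feigin and B.~Tsygan~\cite{FT87,BKR13}, the non-empty cyclic words of a free resolution compute the reduced cyclic homology. For a polynomial algebra the latter is $\Omega^k/d\Omega^{k-1}$ in degree $k\ge1$~\cite{Lod98}. This proves the vanishing. It also shows that, as $SL_3$-modules, $H_2$ and $H_1$ are the spaces of $3$-forms and of closed $2$-forms. The grading of forms by polynomial degree corresponds to giving $X_i,\Theta_i,S$ the degrees $1,2,3$, and the graded pieces are irreducible.

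The maps $\rho_1,\rho_2$ are equivariant, and they vanish on boundaries because $d=0$ for $n=1$. The cycle $\Tr X_1^m\Theta_2$ is mapped to $x_1^m\p_2$, and Example~\ref{ex:A} provides a cycle mapped to $x_1^m$. Schur's lemma finishes the proof.
\end{proof}

\subsection{The potential of a simple singularity}

Put $\wt S=1$, $\wt X_i=d_i$ and $\wt\Theta_i=\frac h2+1-d_i$. These weights are positive. The bracket and $\Delta$ lower the weight by $\frac h2+1$, and $d$ raises it by $\frac h2$.

\begin{theorem}\label{thm:existence}~\\
1. The unfolding $f_v$ has a noncommutative open potential $\cV$ of weight $h+1$ with coefficients in $\QQ[v]$. It is a finite sum of traces.\\
2. Every such potential satisfies $\Delta\cV=0$.
\end{theorem}
\begin{proof}
1. Lemma~\ref{lem:homology} holds over $\QQ$ and gives $\cV_1$. If $\cV_1,\ldots,\cV_{k-1}$ are known, then by the Jacobi identity the right-hand side of~\eqref{eq:recursion} is a cycle. Its degree is $2k-1\ge3$, so it is a boundary. We can choose $\cV_k$ of weight $h+1$ because $d$ is homogeneous. There are only finitely many words of weight at most $h+1$.

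2. Put $D:=\{\Gamma+\cV|_{v=0},\cdot\}$. We first show that an odd element $\vartheta\in\cL$ of weight at most $\frac h2$ with $D\vartheta=0$ is zero. Otherwise, its component of lowest degree is a non-zero $d$-cycle. It is not a boundary, because boundaries have weight greater than $\frac h2$. By Lemma~\ref{lem:homology}, this component has degree $1$, and its image $\sum a_i\p_i$ under $\rho_1$ is not zero. For $n=1$ and $\theta=0$ the coefficient of $s$ in $D\vartheta$ is $\sum a_i\p_if$, so this sum vanishes. Since the $\p_if$ form a regular sequence, $\sum a_i\theta_i$ is a polynomial combination of the elements $\p_if\,\theta_j-\p_jf\,\theta_i$. These have weight $\frac h2+d_k$, where $\{i,j,k\}=\{1,2,3\}$, which is a contradiction.

Applying $\Delta$ to the master equation, we get $\{\Gamma+\cV,\Delta\cV\}=0$. Suppose that $\Delta\cV\ne0$, and take the coefficient of a monomial in $v$ of the lowest weight that occurs in it. This coefficient is killed by $D$, is odd, and has weight at most $\frac h2$. Write it as $\sum\vartheta_j\omega_j$, where the $\vartheta_j\in\cL$ are odd, and the $\omega_j\in\CC n\oplus\cL$ are even, homogeneous and linearly independent. The part of $D\sum\vartheta_j\omega_j$ with two even factors is $\sum D(\vartheta_j)\omega_j$. Here the first factors have weight greater than $\frac h2$ and the second ones have weight less than $\frac h2$. Therefore $D\vartheta_j=0$ for each $j$, and so $\vartheta_j=0$, a contradiction.
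\end{proof}

\begin{remark}
Equations~\eqref{eq:recursion} are solved separately for each monomial in $v$. In particular, any potential of $f$ of weight $h+1$ extends to one of $f_v$. Our results hold for every choice of $\cV$. A definite one is obtained by always taking the solution with the least sum of squares of coefficients.
\end{remark}

\subsection{Critical values and periods}

Suppose that $\varphi$ has a non-degenerate critical point with critical value $u$ and vanishing cycle $\beta$. The square of the period $s_\beta(\lambda)$ is a power series in $\lambda-u$ with a simple zero. The function $w/s=\varphi+O(s)$ has a unique critical point $x(s)$ near the given one, and we put $F^o(s):=w(s,x(s))\in\CC[[s]]$.

\begin{proposition}\label{prop:period}
The series $\lambda(s):=\frac{dF^o}{ds}$ satisfies $s_\beta(\lambda(s))^2=s^2$.
\end{proposition}
\begin{proof}
Adding scalars to $X_1,X_2,X_3$ preserves $\Gamma$, $\cV_0$ and the bracket. So we can assume that the critical point is the origin and work with formal power series. For odd $\vartheta\in\cL$ the operator $\exp\{\vartheta,\cdot\}$, when it converges, preserves the master equation.

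First we show that $F^o$ depends only on $\varphi$. Suppose that two potentials $\cV,\cV'$ of $\varphi$ agree in degrees less than $2k$. Then $\cV_k-\cV'_k$ is a cycle, and by Lemma~\ref{lem:homology} it equals $d\vartheta$ with $\deg\vartheta=2k+1$. Applying $\exp\{\pm\vartheta,\cdot\}$ to $\Gamma+\cV'$, we make the potentials agree in degree $2k$ as well. The effect on $w$ is a substitution $x\mapsto x+O(s^k)$, which does not change the critical value. Since $k$ is arbitrary, the claim follows.

Next, $F^o$ is invariant under formal volume-preserving changes of $x$. This is clear for the group $SL_3$. A change that is tangent to the identity is the exponential of a divergence-free vector field vanishing to second order. By Lemma~\ref{lem:homology} this field lifts, degree by degree, to a cycle $\vartheta$ of degree $1$. The operator $\exp\{\pm\vartheta,\cdot\}$ fixes $\Gamma+\cV_0$ and acts on $w$ by the given change of variables.

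By the theorem of J.~Vey~\cite{Vey77}, a Morse germ is equivalent under such changes to a function of $\sum x_i^2$. Its class is therefore determined by the series $s_\beta^2$. For $\varphi=Q'(x_1)+x_2x_3$ the form $dx_1dx_2dx_3/d\varphi$ is $\pm dx_1\,dx_2/x_2$, so $s_\beta(\lambda)$ is the difference of the two small roots of $Q'=\lambda$. Every series $s_\beta^2$ arises in this way, and it remains to consider Example~\ref{ex:A}. There
$$
w=sx_2x_3+Q\left(x_1+\tfrac s2\right)-Q\left(x_1-\tfrac s2\right),
$$
and at the critical point $Q'(x_1+\frac s2)=Q'(x_1-\frac s2)=\p_sw=\lambda(s)$. So $s$ is the difference of the two roots.
\end{proof}

\section{The critical locus and the open WDVV equations}\label{sec:critical}

From now on $\cV$ is a potential from Theorem~\ref{thm:existence}. Define
$$
\Sigma:=\{(v,s,x)\in\CC^N\times\CC^4\mid\p_{x_i}(w/s)=0,\ 1\le i\le3\},\qquad\lambda:=\p_sw,\qquad F^o:=w|_\Sigma.
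$$
Denote by $W_\alpha$ the stabilizer of a root.

\begin{theorem}\label{thm:critical}~\\
1. The scheme $\Sigma$ is an affine space. The map $(v,\lambda)\colon\Sigma\to\CC^N\times\CC$ is finite, and the period map identifies it with $\fh/W_\alpha\times\CC\to\fh/W\times\CC$. The points over a regular pair $(v,\lambda)$ correspond to the roots $\alpha$, and $s=s_\alpha(v,\lambda)$.\\
2. The map $(v,s)\colon\Sigma\to\CC^N\times\CC$ is finite of degree $N$. The algebraic function $F^o(t,s)$ has weight $h+1$ and satisfies equations~\eqref{eq:oWDVV1},~\eqref{eq:oWDVV2} and $\frac{\p F^o}{\p t^1}=s$.
\end{theorem}
\begin{proof}
For $s=0$ the equations of $\Sigma$ are $\p_if_v=0$, and by versality their differentials at the origin are independent. Since all weights are positive, $\Sigma$ is a weighted affine space. The fibre of $(v,s)$ over the origin is the spectrum of the local algebra of $f$, so this map is finite of degree $N$.

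The polynomial $\prod_\alpha(s-s_\alpha(v,\lambda))\in\CC[v,\lambda,s]$ is irreducible, because $W$ acts transitively on the roots. By Proposition~\ref{prop:period} it vanishes on an open subset of $\Sigma$, and hence on $\Sigma$. So $s$ is integral over $\CC[v,\lambda]$, and the map $(v,\lambda)$ is finite. By the weighted B\'ezout formula its degree is $N\cdot\wt\lambda/\wt s=Nh$. Therefore $s$ generates the function field of $\Sigma$ over $\CC(v,\lambda)$. Thus $\Sigma$ and $\fh/W_\alpha\times\CC$ are finite normal covers with the same function field, which proves part 1.

The only term of $w$ containing $v_1$ is $v_1s$, since $\wt v_1=h$. This gives $\frac{\p F^o}{\p t^1}=s$. It suffices to check the open WDVV equations near a generic point of $\Sigma\cap\{s=0\}$. There $F^o_s=\lambda$, and the Legendre transform $\Phi(t,\lambda):=F^o-\lambda s$ equals $-\int_{u_i}^\lambda s_\beta\,d\lambda=-\eta(I^{(-2)}_\beta,e)$. By~\eqref{eq:GM} we have $\Phi_{ij}=c_{ij}^l\p_ls_\beta$. Since $F^o_i=\Phi_i$ and $\p_ls_\beta=-F^o_{ls}/F^o_{ss}$, we obtain
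$$
F^o_{ij}=\Phi_{ij}-\p_is_\beta\,F^o_{js}=\frac{F^o_{is}F^o_{js}-c_{ij}^lF^o_{ls}}{F^o_{ss}}.
$$
This is~\eqref{eq:oWDVV2}. It implies that the left-hand side of~\eqref{eq:oWDVV1}, multiplied by $F^o_{ss}$, equals $F^o_{is}F^o_{js}F^o_{ks}-c_{ij}^lc_{lk}^mF^o_{ms}$, which is symmetric in $i,j,k$.
\end{proof}

For generic $v$ the fibre $\Sigma_v$ is therefore a smooth curve, and $\lambda\colon\Sigma_v\to\CC$ is branched only over $u_1,\ldots,u_N$. Let $\beta$ be the cycle that vanishes at $u_i$. We define the {\it type} of a point over $u_i$ to be $|(\alpha,\beta)|$, where $\alpha$ is a sheet through this point. The points of type $0$ are unramified. At a point of type $1$ the sheets $\alpha$ and $\alpha-\beta$ with $(\alpha,\beta)=1$ meet, and at the point of type $2$ the sheets $\pm\beta$ meet. At these ramification points both $y$ and $s$ are local coordinates. The zeros of $s$ on $\Sigma_v$ are exactly the $N$ points of type $2$. If $p\in\Sigma_v$ lies on the sheet $\alpha$, we write $I^{(k)}(p)$ and $\bff(p)$ for $I^{(k)}_\alpha(v,\lambda(p))$ and $\bff_\alpha(v,\lambda(p))$.

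\section{Kontsevich matrix models for the singularities $A$, $D$ and $E$}

In this section we compute the determinant of the quadratic part of the action and then identify the matrix integral with the ancestor potential.

\subsection{The quadratic part of the action}

Given $p_1,\ldots,p_n\in\CC^4$, let $\diag(p)$ be the corresponding quadruple of diagonal matrices $(X_0,\ldots,X_3)$. We expand
\begin{gather}\label{eq:vertices}
\cW(\diag(p)+Y)=\sum_aw(p_a)+\sum_{k\ge1}\frac1k\sum w_{i_1\ldots i_k}(p_{a_1},\ldots,p_{a_k})(Y_{i_1})_{a_1a_2}\cdots(Y_{i_k})_{a_ka_1}
\end{gather}
with cyclically symmetric polynomial coefficients. Put
$$
H(p,q):=\big(w_{ij}(p,q)\big)_{0\le i,j\le3},\qquad K(p,q):=\det H(p,q).
$$
The polynomial $K$ is symmetric and has weight $4(h+1)-2(h+2)=2h$. The matrix $H(p,p)$ is the Hessian of $w$. Where $s\ne0$, the scheme $\Sigma$ is the critical locus of the family $w-\lambda s$, and so $K(p,p)$ is, up to a unit, the Jacobian of the map $(v,\lambda)$. Thus $K(p,p)\ne0$ over regular pairs, and $K(p,p)$ has simple zeros at the points of type $1$.

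For $\Lambda=\diag(\lambda_1,\ldots,\lambda_n)$ put $\cW_\Lambda:=\cW-\Tr\Lambda S$ and $\cV_\Lambda:=\Gamma+\cV-\Tr\Lambda S$. By the master equation and~\eqref{eq:Gamma},
\begin{gather}\label{eq:equivariant}
\frac12\{\cV_\Lambda,\cV_\Lambda\}=-L_\Lambda,\qquad L_\Lambda:=\sum_{i=0}^3\sum_{a,b}(\lambda_a-\lambda_b)(X_i)_{ab}(\Theta_i)_{ba}.
\end{gather}
If all $p_a$ lie in $\Sigma_v\cup\{s=0\}$ and $\lambda_a=\lambda(p_a)$, then $\diag(p)$ is a critical point of $\cW_\Lambda$. In the next statement $\lambda=\lambda(p)$ and $\lambda'=\lambda(q)$.

\begin{proposition}\label{prop:K}~\\
1. There is a polynomial matrix $P(p,q)$ such that $HP=(\lambda-\lambda')\mathrm{Id}$ for all $v$ and all $p,q\in\Sigma_v\cup\{s=0\}$. For $p\in\Sigma_v$ we have
\begin{gather}\label{eq:K at s=0}
K(p,(0,x))=c\,(\lambda-f_v(x))^2,\qquad c\in\CC^*.
\end{gather}
2. Let $v$ be generic. Along the branch of $\{\lambda=\lambda'\}\subset\Sigma_v^2$ on which $p$ and $q$ lie on the sheets $\alpha$ and $\gamma$, the function $K$ vanishes to order $2-(\alpha,\gamma)$.\\
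3. For generic $v$ we have $(\p_\lambda+\p_{\lambda'})\log K(p,q)=\eta(I^{(0)}(p),I^{(0)}(q))$ on $\Sigma_v^2$.
\end{proposition}
\begin{proof}
1. Let $\pi$ be the bivector part of $\Gamma+\cV$. The part of~\eqref{eq:equivariant} that is linear in the odd variables says that the contraction of $\pi$ with $d\cW_\Lambda$ is the vector field $-L_\Lambda$. We linearize this identity at the critical point $\diag(p,q)$. By the invariance under diagonal matrices, the result splits into blocks, and an off-diagonal block is the required identity.

It follows that $K(p,(0,x))$ divides $(\lambda-f_v(x))^4$ in the polynomial ring $\CC[\Sigma][x]$. The quasi-homogeneous polynomial $\lambda-f_v(x)$ is irreducible, because its specialization $-f$ at the origin of~$\Sigma$ is irreducible. Comparing the weights, we get~\eqref{eq:K at s=0}.

\medskip

2. Denote the order by $m(\alpha,\gamma)$. It is invariant under the monodromy group $W$, and $m(\alpha,\alpha)=0$. By part 1, $K$ has no zeros outside $\{\lambda=\lambda'\}$. Let $\beta$ vanish at $u_i$, and let $r$ be the point of type~$2$ over $u_i$. By~\eqref{eq:K at s=0}, $K(p,r)=c(\lambda-u_i)^2$. If $(\alpha,\beta)=0$, then $\lambda$ is a coordinate on the sheet $\alpha$ near~$u_i$, and we get $m(\alpha,\beta)=2$.

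Near a pair of ramification points over $u_i$ we have $2(\lambda-\lambda')=y^2-y'^2$, and so
\begin{gather}\label{eq:K local}
K=\text{unit}\cdot(y-y')^{m(\alpha,\gamma)}(y+y')^{m(\alpha,\gamma-(\gamma,\beta)\beta)}.
\end{gather}
Taking $\gamma=\beta$ and $y'=0$, we get $m(\alpha,\beta)+m(\alpha,-\beta)=4$ for $(\alpha,\beta)\ne0$. Taking $\gamma=\alpha$ with $(\alpha,\beta)=1$ and $y'=y$, we get $m(\alpha,\alpha-\beta)=1$, since $K(p,p)$ has a simple zero. Any two roots with scalar product $1$ differ by a root, and all roots are conjugate. So these equalities cover all cases.

\medskip

3. Let $\Xi$ be the difference of the two sides. The field $\p_\lambda+\p_{\lambda'}$ is tangent to $\{\lambda=\lambda'\}$. Hence $\Xi$ can have poles only when $p$ or $q$ is a ramification point, and they are at most simple.

We claim that $yy'\Xi$ vanishes at every pair of ramification points. Suppose that both points lie over $u_i$. By~\eqref{eq:K local}, the left-hand side contributes
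$$
m(\alpha,\gamma-(\gamma,\beta)\beta)-m(\alpha,\gamma)=(\alpha,\beta)(\gamma,\beta).
$$
The right-hand side contributes the same number, because $I^{(0)}_\alpha=(\alpha,\beta)e_i/y+O(1)$ by~\eqref{eq:periods and R}. If the points lie over $u_i\ne u_j$, then $K$ is a unit and $\eta(e_i,e_j)=0$, so both contributions vanish.

Now let $q\to\infty$. Rescaling by $\lambda'^{-1/h}$ and using~\eqref{eq:K at s=0} with $v=0$ and $x=0$, we see that $K(p,q)/\lambda'^2$ is holomorphic in $p$ and $\lambda'^{-1/h}$ and takes the constant value $c$ at infinity. Also $I^{(0)}(q)\to0$, since $\p s_\alpha/\p v_i$ has negative weight. So $\Xi\to0$, locally uniformly in $p$ away from the ramification points. The residue of $\Xi$ at a ramification point $p$ is therefore a regular function of $q\in\Sigma_v$ that tends to zero at infinity, and it vanishes. By symmetry $\Xi$ is regular on $\Sigma_v^2$, and for the same reason it is zero.
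\end{proof}

\subsection{The matrix integral}

Let $v\in\CC^N$, and let $p_1,\ldots,p_n\in\Sigma_v$ be such that the numbers $\lambda_a=\lambda(p_a)$ are distinct and are not critical values of $f_v$. Denote the set of such tuples $(v,p_1,\ldots,p_n)$ by $U_n$. The Hessian determinant of $\cW_\Lambda$ at $\diag(p)$ is $\pm\prod_{a,b}K(p_a,p_b)\ne0$. We define $Z_n=1+O(\eps)$ by the formal Gaussian expansion at this critical point:
\begin{gather}\label{eq:Z}
\int e^{\cW_\Lambda/\eps}\,dS\,dX_1dX_2dX_3=\text{const}\cdot\eps^{2n^2}\,\Psi_0\,Z_n,\qquad\Psi_0:=\frac{e^{\sum_a(w(p_a)-\lambda_as(p_a))/\eps}}{\prod_{a,b}K(p_a,p_b)^{1/2}}.
\end{gather}
By Wick's formula, $\log Z_n$ is a sum over connected ribbon graphs with vertices of valency at least~$3$ and faces coloured by $1,\ldots,n$. The vertices carry the tensors $\eps^{-1}w_{i_1\ldots i_k}$ from~\eqref{eq:vertices}, and the edges carry the propagator
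$$
\big\langle(Y_i)_{ab}(Y_j)_{ba}\big\rangle=-\eps\,\big(H(p_a,p_b)^{-1}\big)_{ji}.
$$
A graph of genus $g$ with $m$ faces contributes to the order $j=2g-2+m$ in $\eps$. It has at most $3j$ edges, and its contribution is a regular function on $U_n$ of weight $-(h+1)j$. We shall use that formal Gaussian integrals satisfy Fubini's theorem and vanish on total derivatives.

\begin{theorem}\label{thm:main}
For every simple singularity with $N\ge2$, every $n\ge1$ and every point of $U_n$ we have
$$
Z_n(v;p_1,\ldots,p_n)=\cA_v\Big(-\sum_{a=1}^n\bff(p_a)\Big).
$$
In particular, for $v=0$ the matrix integral is the total descendant potential in Miwa variables.
\end{theorem}
\begin{proof}
Denote the right-hand side by $\tZ_n$. Its coefficients are also regular on $U_n$, and the points with generic $v$ are dense in $U_n$. Suppose that
$$
\log(Z_n/\tZ_n)=\eps^jG+O(\eps^{j+1}),\qquad j\ge1.
$$
We fix a generic $v$ and show that the rational function $G$ on $\Sigma_v^n$ vanishes. It can have poles only along the divisors $\lambda_a=\lambda_b$ and the divisors where some $p_a$ is a point of type $1$ or $2$. We consider these three cases in turn.

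\bigskip

\noindent{\it Case $\lambda_a=\lambda_b$}. The series $\tZ_n$ is regular at a generic point of this divisor, and we prove that $Z_n$ is regular there too. Put $\ell:=\lambda_a-\lambda_b$. By part 1 of Proposition~\ref{prop:K}, the elementary divisors of $H(p_a,p_b)$ along a component of $\{\ell=0\}$ are $1$ and $\ell$. If $\ell$ occurs $m$ times, then $K(p_a,p_b)=\text{unit}\cdot\ell^m$, and we can delete $m$ rows and $m$ columns so that the remaining minor is a unit.

These rows and columns correspond to coordinates $\zeta_1,\ldots,\zeta_m$ among the $(X_i)_{ab}$ and $\zeta'_1,\ldots,\zeta'_m$ among the $(X_i)_{ba}$. Denote their odd partners by $\theta_k,\theta'_k$. Let $M_k\subset\mathrm{Mat}_n^4$ be the subspace where the first $k$ pairs $\zeta,\zeta'$ vanish. The Schur complement of our minor is invertible for $\ell\ne0$. So we can number the coordinates in such a way that, for generic $p$, the critical point of $\cW_\Lambda$ is non-degenerate on each $M_k$.

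By~\eqref{eq:equivariant} and part 2 of Theorem~\ref{thm:existence}, the function $E_0:=e^{\cV_\Lambda/\eps}$ satisfies
\begin{gather}\label{eq:closed}
(\eps^2\Delta+L_\Lambda)E_0=0.
\end{gather}
Let $E_k$ be the coefficient of $\theta_k\theta_k'$ in $E_{k-1}|_{\zeta_k=\zeta'_k=0}$. It is even, it is invariant under diagonal matrices, and it satisfies~\eqref{eq:closed} in the remaining variables. It equals $e^{\cW_\Lambda/\eps}$ times a polynomial in these variables and $\eps^{-1}$. Let $J_k$ be its formal integral over $M_k$, with the odd variables set to zero. We claim that
\begin{gather}\label{eq:localization}
\ell J_{k-1}=\text{const}\cdot\eps^2J_k.
\end{gather}

To see this, integrate $E_{k-1}$ over the coordinates of $M_k$ only, setting their odd partners to zero. By invariance, the result has the form $A(r)+B(r)\theta_k\theta'_k$, where $r=\zeta_k\zeta'_k$ and $B(0)=J_k$. The terms of $\Delta$ along $M_k$ give total derivatives, so~\eqref{eq:closed} becomes $\ell A=\eps^2B'(r)$. The function $B$ is a formal combination of terms $r^le^{cr/\eps}$ with a fixed $c\ne0$, and
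$$
\int r^le^{cr/\eps}d\zeta_kd\zeta'_k=\text{const}\cdot l!\,(-\eps/c)^{l+1}.
$$
Hence the integral of $B'(r)$ is a constant multiple of $B(0)$, which proves~\eqref{eq:localization}.

Thus $\ell^mJ_0=\text{const}\cdot\eps^{2m}J_m$. The critical point on $M_m$ stays non-degenerate at $\ell=0$, so $J_m$ is regular. The denominator of $\Psi_0$ is a unit times $\ell^m$. Therefore $Z_n$ is regular.

\bigskip

\noindent{\it Case of a point of type $1$}. Fix generic $p_2,\ldots,p_n$, and let $p_1$ be close to a point $r$ of type $1$ over~$u_i$. We write $\lambda,s$ for $\lambda_1,s(p_1)$, expand everything in $y$, and put $\cO:=\CC[[\lambda-u_i,\eps]]$.

\begin{lemma}\label{lem:Airy}
Each of the series $\Psi_0Z_n$ and $\Psi_0\tZ_n$ is annihilated by an operator of the form $(\eps\p_\lambda)^2+A\,\eps\p_\lambda+B$ with $A,B\in\cO$.
\end{lemma}
\begin{proof}
We begin with the matrix integral. At $p_1=r$ all blocks of the Hessian except $H(p_1,p_1)$ are invertible. So near this point the critical scheme of the family $\cW_\Lambda$, with the parameter $\lambda$, is the germ $(\Sigma_v,r)$. Its local ring is free over $\CC\{\lambda-u_i\}$ with the basis $1,s$. Hence every holomorphic germ has the form
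$$
A(\lambda)S_{11}+B(\lambda)+\sum g_I\p_I\cW_\Lambda,
$$
where $I$ runs over the matrix entries. Under the integral the last sum can be replaced by $-\eps\sum\p_Ig_I$. Iterating, we express the integral of $S_{11}^2e^{\cW_\Lambda/\eps}$ as an $\cO$-linear combination of the integrals of $S_{11}e^{\cW_\Lambda/\eps}$ and $e^{\cW_\Lambda/\eps}$. This is the required equation, because $\eps\p_\lambda$ inserts $-S_{11}$.

For $\tZ_n$ we use Givental's method of conjugating a vertex operator by the $R$-matrix~\cite{Giv03}. Define a linear function of $\xi$ by $b(\xi):=\sum_kb_k\xi^i_k$. By~\eqref{eq:periods and R}, for any $\bg=\sum g_kz^k$ we have
\begin{gather}\label{eq:b}
b(R^{-1}\bg)=\frac12\sum_{k\ge0}\eta(I_\beta^{(-k-1)},g_k).
\end{gather}
In particular, $\Phi_0:=-b(zR^{-1}e)$ satisfies $\p_\lambda\Phi_0=-\frac12s_\beta$. Put
$$
\chi(\xi):=y^{-1/2}e^{\Phi_0/\eps}e^{b(\xi)}\tau_i(\xi-\ba e_i).
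$$
The Taylor coefficients of $\chi$ in $\xi$ lie in $y^{-1/2}e^{\Phi_0/\eps}\CC((y))[[\eps]]$, and they tend to zero $y$-adically in each order in $\eps$. Let $\cM$ be the $\cO$-module generated by $\chi(0)$ and $\frac{\p\chi}{\p\xi^i_0}(0)$. Up to the common factor, these generators are $1+O(\eps)$ and $y+O(\eps)$. So $\cM$ is free of rank $2$, it is closed in this topology, and $\cM/\eps\cM\cong\CC[[y]]$.

By the Witten--Kontsevich theorem, $\psi:=\chi/\tau_i$ is a wave function of the KdV hierarchy. With $\p_k=\p/\p\xi^i_k$ and $U=\p_0^2\log\tau_i$, this means that
$$
\p_0^2\psi=(y^2-2U)\psi,\qquad\p_k\psi=(A_k\p_0+B_k)\psi,
$$
where $A_k,B_k$ are polynomials in $y^2$ and the $\p_0^lU$. Therefore all Taylor coefficients of $\chi$ lie in $\cM$. Moreover, the string equation for $\tau_i$ gives
$$
\p_\lambda\chi=\Big(\sum_{k\ge0}q_{k+1}\p_k+\frac12(\xi_0^i)^2\Big)\chi,\qquad\text{where}\quad\sum q_kz^k=\eta(e_i,\xi-\eps^{-1}zR^{-1}e).
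$$
So $\cM$ is stable under $\eps\p_\lambda$.

Write the root of $p_1$ as $\frac12\beta+\alpha'$ with $(\alpha',\beta)=0$. Then $\sum_a\bff(p_a)=\frac12\bff_\beta+\bg$, where $\bg$ is holomorphic at $\lambda=u_i$. Denote by $[\,\cdot\,]_+$ the part with non-negative powers of $z$. By~\eqref{eq:periods and R} and the definition of $V_{kl}$,
$$
\tfrac12R^{-1}\bff_\beta=\ba e_i+R^{-1}[R\,\bb e_i]_+=\ba e_i-Vb,\qquad Vb:=\sum_{k,l}z^kb_lV_{kl}e_i.
$$
For any $F$, the operator $e^{\frac12V(\p,\p)}$ sends $e^bF$ to $e^{b(\xi)+\frac12b(Vb)}(e^{\frac12V(\p,\p)}F)(\xi+Vb)$. Together with~\eqref{eq:Givental} this gives
\begin{gather}\label{eq:conjugation}
c(\eps)\Big(e^{\frac12V(\p,\p)}\chi\prod_{l\ne i}\tau_l\Big)(-R^{-1}\bg)=y^{-1/2}e^{\Phi_0/\eps}e^{\frac12b(Vb)}e^{-b(R^{-1}\bg)}\tZ_n.
\end{gather}
The left-hand side is a convergent $\cO$-linear combination of the Taylor coefficients of $\chi$, so it lies in $\cM$. The factor $e^{\frac12b(Vb)}$ is a unit of $\cO$.

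It remains to compare the other factors in~\eqref{eq:conjugation} with $\Psi_0$. Consider the power series in $y$
$$
\Upsilon:=\frac12\log\Big(y^{-1}\prod_{a,b}K(p_a,p_b)\Big)-b(R^{-1}\bg)
$$
and the operator $\mathcal D:=\sum_a\p_{\lambda_a}$. Since $\mathcal Dg_k=-g_{k+1}$, the derivative of~\eqref{eq:b} telescopes to $\frac12\eta(I_\beta^{(0)},g_0)$. By part 3 of Proposition~\ref{prop:K},
$$
\mathcal D\Upsilon=\frac18\eta(I_\beta^{(0)},I^{(0)}_\beta)+\frac12\eta(g_0,g_0)-\frac1{2y^2}.
$$
This is even in $y$, so $\mathcal D$ kills the odd part of $\Upsilon$. As $\p_\lambda=y^{-1}\p_y$, the odd part cannot have a lowest term, and it vanishes.

We conclude that $\Psi_0\tZ_n\in e^{\Phi_1/\eps}\cM$, where $\p_\lambda\Phi_1=-s_{\alpha'}$ is holomorphic at $u_i$. This module is also stable under $\eps\p_\lambda$. Modulo $\eps$, the elements $\Psi_0\tZ_n$ and $\eps\p_\lambda(\Psi_0\tZ_n)$ become a unit of $\CC[[y]]$ and its product with $-s$. So they form a basis of the module. Expressing $(\eps\p_\lambda)^2(\Psi_0\tZ_n)$ in this basis, we get the required equation.
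\end{proof}

By the lemma, $\nu:=\eps\p_\lambda\log(\Psi_0Z_n)=-s+O(\eps)$ satisfies a Riccati equation
$$
\nu^2+\eps\p_\lambda\nu+A\nu+B=0,
$$
and the series $\widetilde\nu$ defined by $\tZ_n$ satisfies one with coefficients $\widetilde A,\widetilde B\in\cO$. We have $\nu-\widetilde\nu=\eps^{j+1}\p_\lambda G+O(\eps^{j+2})$. Since $1$ and $s$ are linearly independent over $\CC[[\lambda-u_i]]$, subtracting the two equations shows that $A\equiv\widetilde A$ and $B\equiv\widetilde B$ modulo $\eps^{j+1}$. In the next order we find that $(A|_{\eps=0}-2s)\p_\lambda G\in\CC[[y]]$. The leading order of the Riccati equation gives $A|_{\eps=0}=s(y)+s(-y)$, so $A|_{\eps=0}-2s$ is $y$ times a unit. Thus $\p_yG$ is regular at $y=0$, and so is $G$.

\bigskip

\noindent{\it Case of a point of type $2$}. By the previous cases, $G$ is regular on the subset of $\Sigma_v^n$ where all $s(p_a)$ are non-zero. Choose generic constants $c_1,\ldots,c_n$ and restrict $G$ to the curve
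$$
s(p_a)=c_a\sigma,\qquad1\le a\le n,
$$
which is finite over the line with the coordinate $\sigma$.

Let $\sigma\to0$. Then each $p_a$ tends to a point of type $2$. If $p_a$ and $p_b$ have different limits, then $H(p_a,p_b)^{-1}$ is bounded. Suppose that they have the same limit $r$, where we allow $a=b$. We have $H(r,r)=0$. Indeed, the entries $w_{xx}$ and $w_{sx}$ vanish because $w=sf_v+O(s^2)$, and then $w_{ss}=d\lambda/ds$ vanishes because $r$ is a ramification point. By~\eqref{eq:K local}, $K=\text{unit}\cdot(y+y')^4$ near $(r,r)$. So Cramer's rule gives $H(p_a,p_b)^{-1}=O(\sigma^{-1})$, and the coefficient of $\eps^j$ in $\log Z_n$ is $O(\sigma^{-3j})$.

On the other side, $I^{(k)}(p_a)=O(\sigma^{-2k-1})$. So a correlator with $2g-2+m=j$ has a pole of order at most $2(3g-3+m)+m=3j$. Therefore $\sigma^{3j}G$ is bounded near $\sigma=0$.

Let $\sigma\to\infty$, and rescale $(v,p_1,\ldots,p_n)$ by $\sigma^{-1}$. Along each branch of the curve the rescaled point tends to a point with $v=0$ and $s(p_a)=c_a$. By Theorem~\ref{thm:critical}, on $\Sigma_0\setminus\{0\}$ the ratio $\lambda/s^h$ takes finitely many values, all of them non-zero. So for generic $c_a$ the limit belongs to $U_n$. By~\eqref{eq:weight of correlators}, the function $G$ on $U_n$ has weight $-(h+1)j$. Hence $G=O(\sigma^{-(h+1)j})$.

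Since $h>2$, the function $\sigma^{3j}G$ tends to zero at infinity. It is holomorphic on the normalization of the curve, and so it vanishes. Such curves sweep out a dense subset of $\Sigma_v^n$. Thus $G=0$, and the theorem follows by induction on $j$.
\end{proof}

\subsection{Ribbon graphs and examples}

Let $\mathrm{RG}_{g,m}$ be the finite set of connected ribbon graphs of genus $g$ with $m$ numbered faces and with vertices of valency at least $3$. For such a graph $\mathsf G$, attach the point $p_a$ to the $a$-th face, the tensors $w_{i_1\ldots i_k}$ to the vertices and the propagators $-H^{-1}$ to the edges. Denote the full contraction by $w_{\mathsf G}(p_1,\ldots,p_m)$.

\begin{corollary}\label{cor:ribbon}~\\
1. For $m\ge1$ and $2g-2+m>0$ we have
$$
\big\langle\bff(p_1),\ldots,\bff(p_m)\big\rangle^v_g=(-1)^m\sum_{\mathsf G\in\mathrm{RG}_{g,m}}\frac{w_{\mathsf G}(p_1,\ldots,p_m)}{|\mathrm{Aut}\,\mathsf G|}.
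$$
2. For $v=0$ these identities determine all the descendant correlators with $m\ge1$.
\end{corollary}
\begin{proof}
1. Fix $2g-2+m$, and denote the difference of the two sides by $D_m$. By Theorem~\ref{thm:main}, for every finite set of generic points $\{p_a\}_{a\in I}$ we have
$$
\sum_m\frac{(-1)^m}{m!}\sum_{a_1,\ldots,a_m\in I}D_m(p_{a_1},\ldots,p_{a_m})=0.
$$
If $m$ is the largest index with $D_m\ne0$, then the alternating sum of these identities over $I\subset\{1,\ldots,m\}$ gives $D_m=0$, a contradiction.

2. For $v=0$ homogeneity gives $\p s_\alpha/\p v_i=c_i(\alpha)\lambda^{-m_i/h}$, and so
$$
-\eta\Big(\bff_\alpha,\frac{\p}{\p v_i}\Big)=c_i(\alpha)\sum_{k\ge0}\frac{m_i}{h}\Big(\frac{m_i}h+1\Big)\cdots\Big(\frac{m_i}h+k-1\Big)\lambda^{-\frac{m_i}h-k}z^k.
$$
Terms with different $k$ have different exponents, because $0<m_i<h$. The vectors $(c_i(\alpha))_i$ span $\CC^N$, because the period map is a local isomorphism outside the discriminant. Hence the vectors $\bff(p)$ span $T_0\CC^N[z]/(z^k)$ for every $k$.
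\end{proof}

\begin{example}\label{ex:explicit}
We give the actions for $D_4$ and $E_6$ at $v=0$, writing $X,Y,Z$ for $X_1,X_2,X_3$. They are not used in the proofs. To find them one does not need the terms of $\cV$ with odd variables. We take $\cV$ invariant under the symmetries of $f$ and under the reversal of words combined with $Z\mapsto-Z$, and we normalize $\cW$ by a triangular substitution in $Y$ and $Z$. The remaining coefficients are then fixed by Theorem~\ref{thm:critical} and Proposition~\ref{prop:K}.

For $D_4$, with $f=x^3+y^3+z^2$, we get
$$
\cW=\Tr\Big(X[Y,Z]+S(X^3+Y^3+Z^2)-\tfrac12S^3(XY+YX)-S^2XSY-S^2YSX+\tfrac1{28}S^7\Big).
$$
At the point $p=(s,0,0,0)$ we have $\lambda=s^6/4$, and a direct expansion of the integral gives $\log Z_1=-\frac{38}3\eps s^{-7}+O(\eps^2)$. On the other side of Theorem~\ref{thm:main}, genus $0$ contributes $-12$ to this coefficient and genus $1$ contributes $-\frac23$.

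For $E_6$, with $f=x^4+y^3+z^2$, we get
\begin{align*}
\cW=\Tr\Big(&X[Y,Z]+S(X^4+Y^3+Z^2)\\
&+Y\big(XS^3X-SXS^2X-XS^2XS-SXSXS\big)\\
&-Y\big(S^3X^2+S^2X^2S+SX^2S^2+X^2S^3\big)-S^5Y^2+S^3YS^2Y\\
&+2S^7X^2+S^6XSX+S^5XS^2X-S^9Y+\tfrac5{13}S^{13}\Big).
\end{align*}
At the points $p=(s,0,\pm s^4/\sqrt3,0)$ we have $\lambda=(1\mp2/\sqrt3)^3s^{12}$, and a direct expansion gives
$$
\log Z_1=\frac{6405\pm3699\sqrt3}{8}\,\eps s^{-13}+O(\eps^2).
$$
Here genus $0$ contributes $774\pm447\sqrt3$ and genus $1$ contributes $\frac18(213\pm123\sqrt3)$, again in agreement with Theorem~\ref{thm:main}.
\end{example}

\end{document}
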